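\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\K{\mathbb{K}}
\def\e{\mathrm{e}}
\def\ring{\R[x]}
\def\re{\operatorname{Re}}

\begin{document}

\title[Backward stable s.o.s. certificates]{Backward stable s.o.s. certificates
of polynomial degree on arbitrary real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14P10, 12D15, 13J30, 32A36, 90C22, 90C23}


\keywords{Positivstellensatz; Hilbert's 17th problem; degree bounds;
backward error; semidefinite relaxations}

\begin{abstract}
Let $f,g_1,\ldots,g_m$ be real polynomials in $n$ variables whose degrees add up
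to $D$, and let $0<\epsilon\le 1/2$. We prove the following alternative. Either an
exact sum of squares identity of degree at most
\[40\,(n+1)\,D/\epsilon\]
shows that $f$ is positive at the common real zeros of the $g_j$ with nonzero
coordinates, or $f$ can be made negative at a common real zero by changing each
coefficient of the data by a \emph{relative} amount at most $\epsilon$. The other
zeros are covered by the same statement on the coordinate subspaces.

The zero set may be unbounded and singular. The bound involves neither the size of
the coefficients nor a {\L}ojasiewicz exponent, and its linear growth in $n$ is
optimal. The result extends to semi-algebraic sets. It gives polynomial degree
bounds in Hilbert's 17th problem for well-conditioned and for randomly perturbed
polynomials, and semidefinite relaxations with an a priori backward error. The proof
combines Skoda's division theorem with a parity argument.
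\end{abstract}

\maketitle

\section{Introduction}

Consider polynomials $f,g_1,\ldots,g_m\in\ring=\R[x_1,\ldots,x_n]$ and the set
\begin{equation}
\label{setv}
V:=\{x\in\R^n \mid g_1(x)=\cdots=g_m(x)=0\}.
\end{equation}
We look for a sum of squares (s.o.s.) certificate of the positivity of $f$ on $V$
that needs no hypothesis on $V$, and whose degree is small and known in advance.

The Positivstellensatz of Krivine and Stengle \cite{krivine,stengle} needs no
hypothesis, but the general degree bound of Lombardi, Perrucci and Roy \cite{lpr} is
a tower of five exponentials. For compact $V$, the theorems of Schm\"udgen
\cite{schmudgen} and Putinar \cite{putinar} represent $f+\epsilon$ in a degree that
is polynomial in $1/\epsilon$ \cite{baldi,heijmans}, and the optimal dependence on
$\epsilon$ has recently been announced in \cite{optimal}. The constants in these
bounds depend on the $g_j$.

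For noncompact $V$, Lasserre \cite{lasserre} proved that if $f\ge0$ on $V$, then
\[f+\epsilon\sum_{l=0}^r\sum_{i=1}^n\frac{x_i^{2l}}{l!}+\lambda\sum_{j=1}^mg_j^2\]
is a s.o.s. for large $\lambda$ and $r$. So a perturbation of the data can replace all
assumptions on $V$, but that proof gives no bound on $r$. Effective results on
noncompact sets are due to Reznick \cite{reznick}, Mai and Magron \cite{mai}, and
Klep, Magron and Sch\"otz \cite{klep}. They measure the perturbation against a
\emph{norm} of the data. Such a perturbation may swamp the small coefficients, and it
creates terms that were absent and may dominate at infinity. The resulting degree
bounds can be made arbitrarily large by a change of units $x_i\mapsto t_ix_i$.

{\bf Contribution.} Call $\tilde g$ an \emph{$\epsilon$-perturbation} of
$g=\sum_\alpha g_\alpha x^\alpha$ if
\[|\tilde g_\alpha-g_\alpha|\le\epsilon\,|g_\alpha|\qquad\mbox{for all }\alpha.\]
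This is the error made by storing $g$ in floating point. Zero coefficients remain
zero, and the notion does not depend on units. Let $D:=\deg f+\sum_j\deg g_j$. We
prove that for \emph{all} data and all $0<\epsilon\le1/2$, at least one of the
following holds (Theorem \ref{thmain}).

\smallskip
(A) There is an identity of degree at most $40(n+1)D/\epsilon$,
\begin{equation}
\label{intro-1}
p\,f=\Theta^k+q+\sum_{j=1}^m u_j\,g_j,
\end{equation}
in which $p,q$ are s.o.s. and $\Theta$ is an explicit nonzero sum of squares of
monomials.

(B) Some $\epsilon$-perturbation of $f$ is negative at a common real zero of some
$\epsilon$-perturbations of the $g_j$.
\smallskip

The identity (\ref{intro-1}) concerns the \emph{unperturbed} data, and it proves that
$f>0$ on $V\cap\{\Theta\neq0\}$. Thus an inequality that survives small relative
errors in its coefficients has an exact proof of polynomial degree, however large,
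singular or badly scaled $V$ may be. The certificate is also sparse: its exponents
lie in a dilate of the sum of the Newton polytopes of the data.

The same holds on semi-algebraic sets (Corollary \ref{corosemi}). For $V=\R^n$ we get
denominators of degree $O(n\deg f/\epsilon)$ in Hilbert's 17th problem, and a
polynomial bound after a random relative perturbation of an arbitrary polynomial
(Corollary \ref{corohilbert}). The factor $n$ is necessary even for constant degree
and constant $\epsilon$, and without the factor $\Theta^k$ the degree can be
exponential (Proposition \ref{propsharp}). For optimization, we obtain semidefinite
programs (SDP) with matrices of order at most $(111D/\epsilon)^n$ and a backward error
$4\epsilon$ (Theorem \ref{thcomp}).

We do not obtain a polynomial bound that is free of $\epsilon$, or one that is
logarithmic in $1/\epsilon$. In particular the theorem says nothing when $f$ vanishes
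at a point of $V$ with nonzero coordinates, because (B) then holds.

The closest earlier bounds that do not depend on the coefficients are the tropical
Nullstellensatz of Grigoriev and Podolskii \cite{gp} and the tropical
Positivstellensatz of Akian, B\'ereau and Gaubert \cite{abg}. They also have the shape
$O(nD)$, but they concern tropical polynomials, which record only the orders of
magnitude of the terms. Here the signs and the actual values count.

{\bf Methodology.} The proof has three ingredients.

1. If (B) fails, we derive one inequality on $(\C\setminus\{0\})^n$ for each of the
$2^n$ orthants. Averaging its powers over the orthants gives a sum of squares of
monomials that is exponentially small, relative to a suitable weight, at all complex
points.

2. Skoda's division theorem \cite{skoda} turns this pointwise estimate into an
inequality between Gram matrices, and so into an identity. Skoda's constant does not
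depend on the functions by which one divides, which is why our bound is uniform.
Brownawell \cite{brownawell} used that theorem for the complex Nullstellensatz.
Hilbert spaces of holomorphic functions were used to produce Hermitian sums of
squares by Quillen \cite{quillen}, Catlin and D'Angelo \cite{catlin}, and Varolin
\cite{varolin}.

3. The division is carried out in the variables $w_i=\sqrt{x_i}$. A counting argument
over $\F_2$ shows that returning to squares of polynomials in $x$ costs a factor $4^n$
in the \emph{size} of the estimate. The gain from step 1 absorbs this factor, so that
the $2^n$ orthants cost only a factor $O(n)$ in the \emph{degree}.

Notation is fixed in \S\ref{notation}. Section \ref{preliminaries} contains step 1
and states the effective real Nullstellensatz on which everything rests. The main
result and its consequences are in \S\ref{mainsection}, the longer proofs in
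\S\ref{proofs}, and two auxiliary statements in the Appendix.

\section{Notation and definitions}
\label{notation}

Put $\T^n:=(\R\setminus\{0\})^n$ and $\Omega:=(\C\setminus\{0\})^n$. Products, squares
and absolute values of points of $\C^n$ are taken coordinate by coordinate, so that
$|z|=(|z_1|,\ldots,|z_n|)$. The Euclidean norm is $\Vert\cdot\Vert$, and
$[M]:=\{1,\ldots,M\}$.

The \emph{Newton polytope} $N(g)$ of $g=\sum_\alpha g_\alpha x^\alpha$ is the convex
hull of the exponents $\alpha$ with $g_\alpha\ne0$. We associate with $g$ the
polynomials
\[\hat g(x):=\sum_\alpha|g_\alpha|\,x^\alpha,\qquad
\theta_g(x):=\sum_\alpha g_\alpha^2\,x^{2\alpha}.\]
So $\hat g(|x|)$ is the sum of the absolute values of the terms of $g$ at $x$, and
$\theta_g(x)=0$ only if all these terms vanish. The thickening of $V$ at relative
level $\epsilon$ is
\[V_\epsilon:=\{x\in\R^n\mid\ |g_j(x)|\le\epsilon\,\hat g_j(|x|),\quad j=1,\ldots,m\}.\]
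The data $f,g_j$ (and later $h_i$) are always nonzero polynomials. For $n\ge1$ and
$0<\epsilon\le1/2$, let
\begin{equation}
\label{kappa}
\kappa(n,\epsilon):=n+3\lceil 6n/\epsilon\rceil\le 18n/\epsilon+4n\le 20n/\epsilon.
\end{equation}

\section{Preliminaries}
\label{preliminaries}

The first observation is the polynomial form of a theorem of Oettli and Prager
\cite{oettli} on linear systems. It shows that $V_\epsilon$ is the union of the real
zero sets of all $\epsilon$-perturbations of the system.

\begin{prop}
\label{prop0}
Let $g\in\ring$ and $x\in\R^n$. The values at $x$ of the $\epsilon$-perturbations of
$g$ form the closed interval with center $g(x)$ and radius $\epsilon\,\hat g(|x|)$.
\end{prop}

\begin{proof}
They lie in this interval by the triangle inequality. For $|\tau|\le\epsilon$, the
coefficients $g_\alpha+\tau|g_\alpha|\operatorname{sign}(x^\alpha)$ give the value
$g(x)+\tau\hat g(|x|)$.
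\end{proof}

Next we pass from a condition on real points to an inequality at complex points.

\begin{prop}
\label{prop1}
Let $0<\epsilon\le1/2$, and assume that
\begin{equation}
\label{hyp}
\mbox{for every $x\in\T^n$ there is $j$ with }\ |g_j(x)|\ge\epsilon\,\hat g_j(|x|).
\end{equation}
Then for all $z\in\Omega$ and $s\in\{-1,1\}^n$,
\[\prod_{j=1}^m|\hat g_j(sz)|^2\le(1-\epsilon)\,W(z),\quad\mbox{where}\quad
W(z):=\prod_{j=1}^m\Bigl(\hat g_j(|z|)^2+\frac2\epsilon\,|g_j(z)|^2\Bigr).\]
\end{prop}

\begin{proof}
Let $x:=s|z|\in\T^n$, and write $z=x\zeta$ with $|\zeta_i|=1$, so that $sz=|z|\zeta$.
Let $g=g_j$ be given by (\ref{hyp}) at $x$, and put $P:=\hat g(|z|)$. Choose
$\omega\in\C$ with $|\omega|=1$ and $\omega\,\hat g(sz)\ge0$. The numbers
$c_\alpha:=1-\re(\omega\zeta^\alpha)$ are nonnegative, and therefore
\begin{align*}
P-|\hat g(sz)|&=\sum_\alpha|g_\alpha x^\alpha|\,c_\alpha
\ge\Bigl|\sum_\alpha g_\alpha x^\alpha c_\alpha\Bigr|\\
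&=|g(x)-\re(\omega g(z))|\ge\epsilon P-|g(z)|.
\end{align*}
So $|\hat g(sz)|\le(1-\epsilon)P+\epsilon\,(|g(z)|/\epsilon)$. By convexity of the
square, and because $2(1-\epsilon)\ge1$,
\[|\hat g(sz)|^2\le(1-\epsilon)P^2+\frac1\epsilon|g(z)|^2
\le(1-\epsilon)\Bigl(P^2+\frac2\epsilon|g(z)|^2\Bigr).\]
For the other indices $i$, use $|\hat g_i(sz)|\le\hat g_i(|z|)$.
\end{proof}

The core of the paper is the following effective real Nullstellensatz.

\begin{theorem}
\label{null}
Let $n\ge1$ and $0<\epsilon\le1/2$, and assume (\ref{hyp}). Put
$k:=\kappa(n,\epsilon)$, $\Delta:=\sum_jN(g_j)$ and $\Theta:=\prod_j\theta_{g_j}$. Then
there are s.o.s. $\sigma_0,\ldots,\sigma_m\in\ring$ such that
\begin{equation}
\label{null-1}
\sum_{j=1}^m\sigma_j\,g_j^2=\Theta^k+\sigma_0.
\end{equation}
Moreover, $\sigma_0$ and the $\sigma_jg_j^2$ are sums of squares of polynomials whose
Newton polytopes lie in $k\Delta$.
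\end{theorem}

It is proved in \S\ref{proofnull}, with the help of one external result.

\begin{theorem}[Skoda {\cite[Th\'eor\`eme 1]{skoda}}]
\label{skoda}
Let $O\subset\C^n$ be open and pseudoconvex, let $\varphi$ be plurisubharmonic on $O$,
and let $a=(a_1,\ldots,a_T)$ be holomorphic on $O$. Let $\beta>1$ and
$\nu:=\min(n,T-1)$. If $u$ is holomorphic on $O$ and
\[A:=\int_O|u|^2\,\Vert a\Vert^{-2\beta\nu-2}\,\e^{-\varphi}\,d\mathrm{vol}<\infty,\]
then $u=\sum_ta_tu_t$ for holomorphic functions $u_t$ that satisfy
\[\sum_t\int_O|u_t|^2\,\Vert a\Vert^{-2\beta\nu}\,\e^{-\varphi}\,d\mathrm{vol}
\le\frac{\beta}{\beta-1}\,A.\]
\end{theorem}

\section{Main result}
\label{mainsection}

\begin{theorem}
\label{thmain}
Let $f,g_1,\ldots,g_m\in\ring$, with $n,m\ge0$, and let $0<\epsilon\le1/2$. Put
\[k:=\kappa(n+1,\epsilon),\qquad\Delta:=N(f)+\sum_jN(g_j),\qquad
\Theta:=\theta_f\prod_j\theta_{g_j}.\]
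Then at least one of the following holds.

{\rm (A)} There are s.o.s. $p,q\in\ring$ and polynomials $u_j\in\ring$ such that
\begin{equation}
\label{main-1}
p\,f=\Theta^k+q+\sum_{j=1}^mu_j\,g_j,
\end{equation}
and the Newton polytopes of $pf$, $q$ and the $u_jg_j$ lie in $2k\Delta$. In
particular, their degrees are at most $40(n+1)D/\epsilon$, where
$D:=\deg f+\sum_j\deg g_j$.

{\rm (B)} There are $\epsilon$-perturbations $\tilde f,\tilde g_j$ of $f,g_j$ and a
point $x\in\T^n$ such that $\tilde g_1(x)=\cdots=\tilde g_m(x)=0$ and $\tilde f(x)<0$.
\end{theorem}

The proof is in \S\ref{proofmain}. By Proposition \ref{prop0}, the theorem says that
(A) holds as soon as $f(x)\ge\epsilon\hat f(|x|)$ on $V_\epsilon\cap\T^n$.

\begin{remark}
\label{remark-1}
(i) The identity (\ref{main-1}) gives $f>0$ on $V\cap\{\Theta\ne0\}$. This set contains
$V\cap\T^n$, and it is all of $V$ if the data have nonzero constant terms. In general,
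suppose that $f(x)\ge\epsilon\hat f(|x|)$ on $V_\epsilon$. Restrict the data to a
coordinate subspace and discard the $g_j$ that become zero. If $f$ becomes zero, there
is nothing to prove on that subspace. Otherwise (A) holds for the restricted data. So
at most $2^n$ identities, all within the same degree bound, prove that $f\ge0$ on $V$.

(ii) For fixed Newton polytopes and rational $\epsilon$, Theorem \ref{thmain} is a
first-order sentence about ordered fields. By Tarski's principle it holds, with the
same bound, over every real closed field. The theorems of Schm\"udgen and Putinar do
not have this property.

(iii) The multiplier $p$ is needed. The polynomial
$f=x_1^4x_2^2+x_1^2x_2^4+1-x_1^2x_2^2$ is well known not to be a s.o.s., and the
arithmetic-geometric mean inequality gives $f(x)\ge\frac12\hat f(|x|)$. The same is
true of each $f(t_1x_1,t_2x_2)$ with $t\in\T^2$, so Theorem \ref{thmain} gives one
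degree bound for this whole family. The bound of \cite{reznick} applies to none of its
members, since their homogenizations have real zeros.
\end{remark}

\subsection{The case of a semi-algebraic set}

Let $h_1,\ldots,h_s\in\ring$ and
\[\K:=\{x\in V\mid h_1(x)\ge0,\ldots,h_s(x)\ge0\}.\]
The \emph{preordering} of the $h_i$ consists of the sums
$\sum_{J\subset[s]}\sigma_J\prod_{i\in J}h_i$ with s.o.s. $\sigma_J$.

\begin{corollary}
\label{corosemi}
Let $0<\epsilon\le1/2$ and $k:=\kappa(n+s+1,\epsilon)$. Let $\Delta$ be the sum of the
Newton polytopes of $f$, the $g_j$ and the $h_i$, and let
$\Theta:=\theta_f\prod_j\theta_{g_j}\prod_i\theta_{h_i}$. Then at least one of the
following holds.

{\rm (A)} The identity (\ref{main-1}) holds with $p,q$ in the preordering of the $h_i$.
The $u_jg_j$ and all the summands of $pf$ and $q$ have their Newton polytopes in
$2k\Delta$.

{\rm (B)} There are $\epsilon$-perturbations of the data and a point $x\in\T^n$ such
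that $\tilde g_j(x)=0$ for all $j$, $\tilde h_i(x)>0$ for all $i$, and $\tilde f(x)<0$.
\end{corollary}

This is also proved in \S\ref{proofmain}. Remark \ref{remark-1}(i) applies with $\K$
in place of $V$.

\subsection{Hilbert's 17th problem and lower bounds}

Part (b) below is a smoothed analysis in the sense of Spielman and Teng
\cite{spielman}, with noise that preserves the support and the order of magnitude of
each coefficient.

\begin{corollary}
\label{corohilbert}
Let $f\in\ring$ have degree $d$ and $t$ terms.

{\rm (a)} Let $0<\epsilon\le1/2$. If $f(x)\ge\epsilon\hat f(|x|)$ on $\R^n$, then there
is a s.o.s. $p\ne0$ such that $pf$ is a s.o.s. of degree at most $40(n+1)d/\epsilon$.

{\rm (b)} Let $0<\rho\le1/2$ and $0<\eta<1$. Let
$f_\xi:=\sum_\alpha\xi_\alpha f_\alpha x^\alpha$, where the $\xi_\alpha$ are independent
and uniform on $[1-\rho,1+\rho]$. With probability at least $1-\eta$, either $f_\xi$
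takes a negative value, or there is a s.o.s. $p\neq0$ such that $pf_\xi$ is a s.o.s. of
degree at most $60(n+1)dt/(\rho\eta)$.
\end{corollary}

Part (a) contains an approximation theorem of the kind proved in \cite{lasserre}. Let
$f\ge0$ on $\R^n$, and let $\theta$ be \emph{any} positive combination of squares of
monomials with $\theta(x)\ge\hat f(|x|)$. Then $f+\epsilon\theta$ satisfies the
hypothesis of (a) with $\epsilon/(1+\epsilon)$ in place of $\epsilon$. So the
perturbation may be fitted to the sizes of the individual coefficients of $f$, at no
cost in the degree.

\begin{prop}
\label{propsharp}
{\rm (a)} There are absolute constants $\epsilon_0,c>0$ such that, for all large $n$,
some $f\in\ring$ of degree $8$ satisfies $f(x)\ge\epsilon_0\hat f(|x|)$ on $\R^n$, while
$\deg(pf)>cn$ whenever $p\ne0$ and $pf$ are s.o.s.

{\rm (b)} There are $n+1$ polynomials $g_j$ of degree at most $2$ in $n+1$ variables,
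with $V_\epsilon=\emptyset$ for all $\epsilon<1$, such that every identity
$1+q=\sum_ju_jg_j$ with $q$ a s.o.s. has $\max_j\deg u_j\ge2^{n-1}$.
\end{prop}

A lower bound linear in $n$ for Hilbert's 17th problem was first given by Blekherman,
Gouveia and Pfeiffer \cite{bgp}. The point of (a) is that $\epsilon_0$ does not depend
on $n$. Part (b) is the example of Grigoriev and Vorobjov \cite{gv}. The corollary and
the proposition are proved in \S\ref{proofhilbert} and \S\ref{proofsharp}.

\subsection{Computational implications}

Let $f$ be nonconstant and fix $0<\epsilon\le1/2$. Call $\gamma\in\R$ \emph{certified}
if, on each coordinate subspace, either $f-\gamma$ restricts to zero or (A) holds for
the restrictions of $f-\gamma$ and the $g_j$, as in Remark \ref{remark-1}(i). Let
$\gamma_\epsilon$ be the supremum of the certified numbers.

For given $\gamma$, the identity (\ref{main-1}) is linear in $p$, $q$ and the $u_j$. So
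testing $\gamma$ amounts to at most $2^n$ SDP feasibility problems. Each has two Gram
matrices, of order at most
\[\binom{n+kD}{n}\le\Bigl(\e\,\frac{n+kD}{n}\Bigr)^n\le(111\,D/\epsilon)^n.\]

\begin{theorem}
\label{thcomp}
For every $V$ as in (\ref{setv}),
\[\inf_{x\in V_\epsilon}\bigl(f(x)-4\epsilon\,\hat f(|x|)\bigr)
\le\gamma_\epsilon\le\inf_{x\in V}f(x).\]
\end{theorem}

\begin{proof}
Let $\gamma$ be certified and $x\in V$. The certificate on the smallest coordinate
subspace containing $x$ gives $f(x)\ge\gamma$. This proves the upper bound.

Now let $\gamma$ be a real number not exceeding the left side. For $x\in V_\epsilon$, put
$F:=\hat f(|x|)$ and $v:=f(x)-\gamma\ge4\epsilon F$. The absolute values of the terms of
$f-\gamma$ at $x$ add up to at most
\[F+|\gamma|\le2F+v\le\frac{v}{2\epsilon}+v\le\frac v\epsilon.\]
By Remark \ref{remark-1}(i), $\gamma$ is certified.
\end{proof}

Thus $\gamma_\epsilon$ is a valid lower bound for the given problem. By Proposition
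\ref{prop0}, it is at least the infimum of the optimal values of the problems obtained
by a $4\epsilon$-perturbation of $f$ and $\epsilon$-perturbations of the $g_j$. This is
backward stability in the sense of numerical analysis. In contrast with
\cite{lasserre}, no minimizer has to exist, no bound on its norm is used, and the order
of the relaxation is explicit. Lasserre and Magron \cite{magron} gave a related
interpretation, with absolute perturbations, of the errors made by SDP solvers. We
bound only the size of the SDP problems, and make no claim on the bit complexity of
solving them.

\section{Proofs}
\label{proofs}

\subsection{Proof of Theorem \ref{null}}
\label{proofnull}

Put $M:=\lceil6n/\epsilon\rceil$ and $r:=M+n$, so that $k=r+2M$.

\smallskip
{\it Step 1: square roots of the variables.} Let $w=(w_1,\ldots,w_n)$, and identify
$\ring$ with a subring of $\R[w]$ by $x=w^2$. A polynomial in $w$ has \emph{parity}
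$\chi\in\F_2^n$ if all its exponents are congruent to $\chi$ modulo $2$. It is
\emph{even} if it has parity $0$, that is, if it is a polynomial in $x$.

For each $j$, form a list consisting of the monomials
\[|g_{j\alpha}\,g_{j\alpha'}|^{1/2}\,w^{\alpha+\alpha'},\]
one for each ordered pair $(\alpha,\alpha')$ of exponents of $g_j$, and of one
\emph{special} entry $(2/\epsilon)^{1/2}g_j(w^2)$. Let $a_1,\ldots,a_T$ be all the
products of one entry from each list, counted with repetition, so that $T\ge2$. Each
$a_t$ is a real polynomial that has a parity $\chi_t$. With $W$ as in Proposition
\ref{prop1},
\begin{equation}
\label{norma}
\Vert a(w)\Vert^2=\sum_t|a_t(w)|^2=W(w^2)>0,\qquad w\in\Omega.
\end{equation}
For $I=(I_1,\ldots,I_\ell)\in[T]^\ell$, write $a_I:=a_{I_1}\cdots a_{I_\ell}$. Call $I$
\emph{plain} if no special entry occurs in this product. For $s\in\{-1,1\}^n$ we have
\[\sum_{t\ \mathrm{plain}}s^{\chi_t}\,a_t^2=\prod_j\hat g_j(sx)^2.\]
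Raise this to the power $\ell$ and average over $s$. Only the even $a_I$ survive, so
\[G_\ell:=\sum_{\substack{I\in[T]^\ell\ \mathrm{plain}\\ a_I\ \mathrm{even}}}a_I^2
=2^{-n}\sum_{s}\prod_j\hat g_j(sx)^{2\ell}\in\ring.\]
Proposition \ref{prop1} and (\ref{norma}) give
\begin{equation}
\label{small}
|G_\ell(w^2)|\le(1-\epsilon)^\ell\,\Vert a(w)\Vert^{2\ell},\qquad w\in\Omega,\quad\ell\ge0.
\end{equation}

\smallskip
{\it Step 2: Hilbert spaces of polynomials.} Choose $\delta>0$ so small that, for
$i=0,\ldots,k$, every integer point of $2i\Delta+[-\delta,\delta]^n$ lies in $2i\Delta$.
The domain $\Omega$ is pseudoconvex, and
\[\varphi(w):=2\sum_{l=1}^n\bigl(\log|w_l|+\delta\,\bigl|\log|w_l|\bigr|\bigr)\]
is plurisubharmonic on it. In the coordinates $w_l=\exp(y_l+\sqrt{-1}\,\vartheta_l)$,
the measure $d\mu:=\e^{-\varphi}d\mathrm{vol}$ is
$\e^{-2\delta\Vert y\Vert_1}dy\,d\vartheta$. So $\mu$ is finite. For $0\le i\le k$, let
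$H_i$ be the space of holomorphic functions $u$ on $\Omega$ with
\[\Vert u\Vert_{(i)}^2:=\int_\Omega|u|^2\,\Vert a\Vert^{-2i}\,d\mu<\infty.\]

Every $u\in H_i$ is a polynomial with $N(u)\subset2i\Delta$. Indeed, with
$\psi(y):=\max_{\alpha\in\Delta}\langle\alpha,y\rangle$, we have
$\Vert a\Vert^2\le C\e^{4\psi(y)}$ for some constant $C$. If $w^\gamma$ occurs in the
Laurent series of $u$, then Parseval's identity in $\vartheta$ gives
\[\int_{\R^n}\exp\bigl(2\langle\gamma,y\rangle-4i\psi(y)-2\delta\Vert y\Vert_1\bigr)\,dy<\infty.\]
The exponent is continuous and positively homogeneous in $y$, so it is nowhere
positive. This means that $\gamma\in2i\Delta+[-\delta,\delta]^n$, and hence
$\gamma\in2i\Delta$.

The measure $\Vert a\Vert^{-2i}d\mu$ is invariant under complex conjugation and under
sign changes of the $w_l$. So $H_i$ is the complexification of its subspace of real
polynomials, and it is the orthogonal sum of its subspaces of given parity. Fix an
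orthonormal basis $(b_\tau)$ of $H_r$ that consists of real polynomials, each of which
has a parity.

Let $H$ be the Euclidean space of the real even elements of $H_k$. As polynomials in
$x$, these have their Newton polytopes in $k\Delta$. Let $B\in\ring$ be the sum of the
squares of an orthonormal basis of $H$. We write $P\preceq Q$ if $Q-P$ is a sum of
squares of elements of $H$.

\smallskip
{\it Step 3: division.} For $r\le i<k$, apply Theorem \ref{skoda} with $\beta=i/\nu$.
Its constant is $i/(i-\nu)\le i/(i-n)\le1+n/M$. So every $u\in H_{i+1}$ can be written
$\sum_ta_tu_t$ with
\[\sum_t\Vert u_t\Vert_{(i)}^2\le(1+n/M)\,\Vert u\Vert_{(i+1)}^2.\]
After $2M$ such divisions, every $u\in H$ takes the form
\[u=\sum_{I,J\in[T]^M}a_I\,a_J\,u_{IJ},\qquad
\sum_{I,J}\Vert u_{IJ}\Vert_{(r)}^2\le\e^{2n}\,\Vert u\Vert_{(k)}^2.\]
In each $u_{IJ}$, keep only the real parts of the coefficients, and only the component
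that has the parity of $a_Ia_J$. As $u$ is real and even, the identity is preserved,
and the norms do not increase.

Let $\mathcal A$ be the set of triples $(I,J,\tau)$, with $I,J\in[T]^M$, for which
$a_Ia_Jb_\tau$ is even. These products belong to $H$. Expanding the $u_{IJ}$ in the basis
$(b_\tau)$ and using Lemma \ref{frame}(b), we obtain
\begin{equation}
\label{lower}
B\preceq\e^{2n}S,\qquad\mbox{where}\quad S:=\sum_{(I,J,\tau)\in\mathcal A}(a_Ia_Jb_\tau)^2.
\end{equation}

\smallskip
{\it Step 4: parity.} For $U\subset[M]$, let $S_U$ be the part of $S$ indexed by the
triples that satisfy
\[\sum_{l\in U}\chi_{I_l}=\sum_{l\in U}\chi_{J_l}=0\quad\mbox{in }\F_2^n.\]
For a fixed triple, these are $2n$ homogeneous linear equations on the indicator vector
of $U$ in $\F_2^M$. They have at least $2^{M-2n}$ solutions, so
\begin{equation}
\label{parity}
S\preceq 2^{2n-M}\sum_{U\subset[M]}S_U.
\end{equation}
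Let $\ell:=|U|$. In a term of $S_U$, the factors of $a_I$ with positions in $U$ have an
even product. So do those of $a_J$, and therefore so do all the remaining factors,
$b_\tau$ included. Conversely, any three such even products give a term of $S_U$. Hence
\[S_U=\Bigl(\sum_{\substack{I\in[T]^\ell\\ a_I\ \mathrm{even}}}a_I^2\Bigr)^2R_\ell,
\qquad\mbox{where}\quad
R_\ell:=\sum_{\substack{K\in[T]^{2M-2\ell},\ \tau\\ a_Kb_\tau\ \mathrm{even}}}(a_Kb_\tau)^2.\]

Let $\mathcal G$ be the cone of sums of squares of elements of $H$, each of which is
divisible in $\ring$ by some $g_j$. A special entry is even. So if $a_I$ is even and $I$
is not plain, then $a_I$ is divisible in $\ring$ by some $g_j$. Separating the plain
terms in the first factor of $S_U$ gives
\begin{equation}
\label{split}
S_U-G_\ell^2\,R_\ell\in\mathcal G.
\end{equation}

\smallskip
{\it Step 5: the plain terms are small.} We now regard $G_\ell^2R_\ell$ as the sum of the
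squares of the even polynomials $G_\ell\,a_Kb_\tau$, where $(K,\tau)$ runs over the index
set of $R_\ell$. Let $c=(c_{K\tau})$ be a real vector with that index set, and put
$v_K:=\sum_\tau c_{K\tau}b_\tau$. We have $\sum_K|a_K|^2=\Vert a\Vert^{4M-4\ell}$. By
(\ref{small}) and the Cauchy--Schwarz inequality,
\[\Bigl|G_\ell\sum_Ka_Kv_K\Bigr|^2\le(1-\epsilon)^{2\ell}\,\Vert a\Vert^{4M}\sum_K|v_K|^2
\qquad\mbox{on }\Omega.\]
Divide by $\Vert a\Vert^{2k}=\Vert a\Vert^{4M+2r}$ and integrate against $\mu$. This gives
\[\Bigl\Vert\sum_{K,\tau}c_{K\tau}\,G_\ell\,a_Kb_\tau\Bigr\Vert_{(k)}^2
\le(1-\epsilon)^{2\ell}\sum_K\Vert v_K\Vert_{(r)}^2=(1-\epsilon)^{2\ell}\,\Vert c\Vert^2.\]
So the polynomials $G_\ell\,a_Kb_\tau$ belong to $H$, and Lemma \ref{frame}(a) yields
\begin{equation}
\label{upper}
G_\ell^2\,R_\ell\preceq(1-\epsilon)^{2\ell}\,B.
\end{equation}

\smallskip
{\it Step 6: conclusion.} By (\ref{lower})--(\ref{upper}), there is $Q\in\mathcal G$ with
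$B\preceq\lambda B+Q$, where
\[\lambda:=(4\e^2)^n\,2^{-M}\sum_{U\subset[M]}(1-\epsilon)^{2|U|}
=(4\e^2)^n\Bigl(1-\epsilon+\frac{\epsilon^2}2\Bigr)^M.\]
As $\epsilon\le1/2$, $\epsilon M\ge6n$ and $\log(4\e^2)<3.4$,
\[\lambda\le\exp\Bigl(3.4\,n-\frac34\,\epsilon M\Bigr)\le\e^{-1.1\,n}<\frac12.\]
Therefore $B\preceq2Q$.

Finally, $\Theta^k=\sum a_I^2$, the sum being over those $I\in[T]^k$ that use only
monomial entries with $\alpha=\alpha'$. These $a_I$ are even, and they satisfy
$|\sum c_Ia_I|^2\le\Vert c\Vert^2\Vert a\Vert^{2k}$. So they belong to $H$, and Lemma
\ref{frame}(a) gives
\[\Theta^k\preceq\mu(\Omega)\,B\preceq2\mu(\Omega)\,Q.\]
As $2\mu(\Omega)Q\in\mathcal G$, this is (\ref{null-1}), with the stated Newton
polytopes. $\qed$

\subsection{Proof of Theorem \ref{thmain} and Corollary \ref{corosemi}}
\label{proofmain}

The theorem is the case $s=0$ of the corollary. Put $h_0:=-f$, and assume that (B)
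fails. By Proposition \ref{prop0}, every $x\in\T^n$ satisfies
$|g_j(x)|>\epsilon\hat g_j(|x|)$ for some $j$, or $h_i(x)\le-\epsilon\hat h_i(|x|)$ for
some $i\in\{0,\ldots,s\}$. As in \cite{lasserre}, introduce slack variables
$z_0,\ldots,z_s$. In the second case,
\[|h_i(x)-z_i^2|\ge\epsilon\,\bigl(\hat h_i(|x|)+z_i^2\bigr)\qquad\mbox{for all }z_i\in\R.\]
So the polynomials $g_j$ and $h_i-z_i^2$ satisfy (\ref{hyp}) on $\T^{n+s+1}$. Let
$\Delta'$ be the sum of their Newton polytopes. We have
$\theta_{h_i-z_i^2}=\theta_{h_i}+z_i^4$. Apply Theorem \ref{null}, and move the squares of
monomials that involve $z$ into the s.o.s. on the right. We get
\begin{equation}
\label{lifted}
\sum_j\sigma_jg_j^2+\sum_i\sigma_i'\,(h_i-z_i^2)^2=\Theta^k+\sigma
\qquad\mbox{in }\R[x,z],
\end{equation}
where every term is a sum of squares of polynomials with Newton polytopes in $k\Delta'$.

Let $\pi:\R[x,z]\to\ring$ be the $\ring$-linear map that sends $z^{2b}$ to
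$\prod_ih_i^{b_i}$ and every other monomial in $z$ to $0$. It vanishes on the multiples of
each $h_i-z_i^2$. Any $v\in\R[x,z]$ can be written
$\sum_Jv_J(x,z^2)\prod_{i\in J}z_i$, with $J\subset\{0,\ldots,s\}$, and then
\[\pi(v^2)=\sum_J\pi\Bigl(v_J(x,z^2)^2\prod_{i\in J}z_i^2\Bigr)
=\sum_Jv_J(x,h)^2\prod_{i\in J}h_i.\]
Hence $\pi(\sigma)=q-pf$, with $p,q$ in the preordering of $h_1,\ldots,h_s$. Applying $\pi$
to (\ref{lifted}) gives (\ref{main-1}), with $u_j:=-\pi(\sigma_j)g_j$.

It remains to check that $\pi$ maps polynomials with exponents in $2k\Delta'$ to
polynomials with exponents in $2k\Delta$. The variable $z_i$ occurs only in $h_i-z_i^2$.
So $(\alpha,2b)\in2k\Delta'$ implies $b_i\le2k$ and
\[\alpha\in2k\sum_jN(g_j)+\sum_i(2k-b_i)\,N(h_i).\]
Consequently $N(x^\alpha\prod_ih_i^{b_i})\subset2k\Delta$. The degree bound follows from
(\ref{kappa}). $\qed$

\subsection{Proof of Corollary \ref{corohilbert}}
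\label{proofhilbert}

Part (a) is Theorem \ref{thmain} with $m=0$. There $p\ne0$, because $\Theta\ne0$.

For (b), put $\tau:=\rho\eta/t$, and let $e_1,\ldots,e_t$ be the standard basis of $\R^t$.
Define closed convex sets $C_0\supset C_1\supset\cdots\supset C_t$ by
\[C_0:=\{\xi\in\R^t\mid f_\xi\ge0\mbox{ on }\R^n\},\qquad
C_i:=\{\xi\mid\xi\pm\tau e_i\in C_{i-1}\}.\]
A line parallel to $e_i$ meets $C_{i-1}$ in an interval, so it meets
$C_{i-1}\setminus C_i$ in a set of length at most $2\tau$. By Fubini's theorem,
$C_{i-1}\setminus C_i$ has probability at most $\tau/\rho$. Thus $C_0\setminus C_t$ has
probability at most $\eta$.

If $\xi\in C_t$, then $\xi+\tau s\in C_0$ for all $s\in\{-1,1\}^t$. As $|\xi_\alpha|\le3/2$,
it follows that
\[f_\xi(x)\ge\tau\,\hat f(|x|)\ge\frac{2\tau}3\,\widehat{f_\xi}(|x|),\qquad x\in\R^n.\]
Now apply (a) with $\epsilon=2\tau/3$. $\qed$

\subsection{Proof of Proposition \ref{propsharp}}
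\label{proofsharp}

(a) Take $c$, $\mathcal E$ and $L$ from Theorem \ref{xor}. For an equation
$E:x_ix_jx_l=b$ of $\mathcal E$, put
\[f_E:=(x_ix_jx_l-b)^2+(x_i^4-1)^2+(x_j^4-1)^2+(x_l^4-1)^2.\]
Let $F$ be the average of the $f_E$, and $f:=F-1/6$. Given $x\in\R^n$, choose
$s\in\{-1,1\}^n$ with $x=s|x|$. If $s$ violates $E$, then $f_E(x)\ge1$. So $F\ge1/3$ and
$f\ge F/2$. The leading form of $f_E$ is positive definite in its three variables, so
$\widehat{f_E}(|x|)\le C(1+f_E(x))$ for an absolute constant $C$. Therefore
\[\hat f(|x|)\le C(1+F(x))+1/6\le(4C+1/2)\,F(x)\le(8C+1)\,f(x),\]
and we take $\epsilon_0:=1/(8C+1)$.

Suppose that $p\ne0$ and $pf$ are s.o.s., and that $\deg(pf)\le cn$. For $t\in\R^n$, put
$L_t(u):=L(u(tx))$. Modulo the polynomials $x_i^2-1$ and the equations of $\mathcal E$,
the polynomial $f(tx)$ reduces, without increase of degree, to a constant $\phi(t)$. The
function $\phi$ is continuous, and $\phi(1,\ldots,1)=-1/6$. We have
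\[0\le L_t(pf)=\phi(t)\,L_t(p)\qquad\mbox{and}\qquad L_t(p)\ge0.\]
So the polynomial $t\mapsto L_t(p)=\sum_\alpha p_\alpha L(x^\alpha)\,t^\alpha$ vanishes near
$(1,\ldots,1)$, and hence identically. But a vertex $\alpha$ of $N(p)$ has even
coordinates, so that $L(x^\alpha)=1$ and $p_\alpha L(x^\alpha)\ne0$. This is a
contradiction.

(b) In the variables $x_0,\ldots,x_n$, take $g_0:=x_0x_1-1$, $g_i:=x_{i+1}-x_i^2$ for
$1\le i<n$, and $g_n:=x_n$. Let $x\in V_\epsilon$ with $\epsilon<1$. Then
$x_n,x_{n-1},\ldots,x_1$ vanish in turn, and $g_0$ gives $1\le\epsilon$, which is false.
So $V_\epsilon$ is empty. Along the curve $x_0=1/t$, $x_i=t^{2^{i-1}}$ ($i\ge1$), an
identity $1+q=\sum_ju_jg_j$ gives $u_n\,t^{2^{n-1}}\ge1$. Letting $t\downarrow0$ shows that
$u_n$ has degree at least $2^{n-1}$ in $x_0$. $\qed$

\section{Appendix}

\subsection{Comparison of sums of squares}

Let $H\subset\ring$ be a finite-dimensional space with a Euclidean norm
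$\Vert\cdot\Vert_H$, and let $B$ be the sum of the squares of an orthonormal basis. As
above, $P\preceq Q$ means that $Q-P$ is a sum of squares of elements of $H$.

\begin{lemma}
\label{frame}
Let $v_1,\ldots,v_N\in H$ and $A>0$.

{\rm (a)} If $\Vert\sum_ic_iv_i\Vert_H^2\le A\Vert c\Vert^2$ for all $c\in\R^N$, then
$\sum_iv_i^2\preceq AB$.

{\rm (b)} If every $u\in H$ equals $\sum_ic_iv_i$ for some $c\in\R^N$ with
$\Vert c\Vert^2\le A\Vert u\Vert_H^2$, then $B\preceq A\sum_iv_i^2$.
\end{lemma}

\begin{proof}
Let $b$ be the column vector of the basis polynomials, and let $Y$ be the matrix whose
columns are the coordinates of the $v_i$. Then $B=b^\top b$ and
$\sum_iv_i^2=b^\top YY^\top b$. In case (a), the eigenvalues of $YY^\top$ are at most $A$.
In case (b), every vector $y$ equals $Yc$ for some $c$ with
$\Vert c\Vert\le\sqrt A\,\Vert y\Vert$. So
\[\Vert y\Vert^2=\langle Y^\top y,c\rangle\le\sqrt A\,\Vert Y^\top y\Vert\,\Vert y\Vert,\]
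and the eigenvalues of $YY^\top$ are at least $1/A$. In both cases the difference in
question has a positive semidefinite Gram matrix in the basis $b$.
\end{proof}

\subsection{Parity equations}

\begin{theorem}[Grigoriev \cite{grigoriev}, Schoenebeck \cite{schoenebeck}]
\label{xor}
There is $c>0$ such that, for all large $n$, there exist a nonempty system $\mathcal E$ of
equations $x_ix_jx_l=b$, with $i,j,l$ distinct and $b=\pm1$, and a linear functional $L$ on
the polynomials of degree at most $cn$, with the following properties. Every point of
$\{-1,1\}^n$ violates at least one third of the equations. The functional satisfies
$L(1)=1$ and is nonnegative on squares. It vanishes on all multiples of degree at most $cn$
of the polynomials $x_i^2-1$, and of the polynomials $x_ix_jx_l-b$ from $\mathcal E$.
\end{theorem}

\end{document}
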